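\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Universal spaces in three variables]{Lipschitz-free spaces and ball algebras in three variables are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq3$. We prove that the Lipschitz-free space over $\R^n$, the space $C^1([0,1]^n)$, and the algebra of the unit ball of $\C^n$ contain every finite-dimensional normed space almost isometrically and with projection constant close to one. Hence these spaces and their duals have no finite cotype and fail Grothendieck's theorem. This settles the cotype problem for smooth functions and for ball algebras in all dimensions except $n=2$. As applications, we embed every finite metric space into the Wasserstein space $\mathcal P_1(\R^3)$ with distortion close to one, and we show that the spaces of Lipschitz functions on $\R^n$, $n\geq3$, are mutually isomorphic and fail the approximation property.
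\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This paper concerns the finite-dimensional structure of three classical Banach spaces: the Lipschitz-free (or transportation cost) space $\F(\R^n)$, the space $C^1([0,1]^n)$, and the algebra $A(\B_n)$ of functions holomorphic in the unit ball $\B_n\subset\C^n$ and continuous on its closure. We call a normed space $E$ a \emph{$c$-retract} of a Banach space $X$ if there are linear operators $J:E\to X$ and $\Psi:X\to E$ with $\Psi J=I$ and $\|J\|\,\|\Psi\|\leq c$. We call $X$ \emph{universal} if every finite-dimensional normed space over the same field is a $c$-retract of $X$ for every $c>1$.

For $n=1$ none of the three spaces is universal. Indeed, $\F(\R)$ and $C^1([0,1])^*$ are $L_1$-spaces, and Bourgain \cite{B84} proved that the dual of the disc algebra has cotype~$2$ and satisfies Grothendieck's theorem (see \cite{Pisier} for background). It is an old problem whether such properties persist in several variables. Bourgain \cite{B86} asked whether the dual of the space of Lipschitz functions on the square has finite cotype. Andoni, Naor, and Neiman \cite{ANN} record the metric form of the question: is there a finite $n$ such that all finite metric spaces embed into the Wasserstein space $\mathcal P_1(\R^n)$ with uniformly bounded distortion?

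We show that all three spaces are universal when $n\geq3$. The case $n=2$, in which Bourgain stated his question, is not decided here.

One step in our proofs resembles the method by which Chepurukhina and Murach \cite{CM}, following Lions and Magenes \cite{LM}, study the spaces $X(T,Y)=\{u\in X:Tu\in Y\}$. If $TR=I+S$ with a harmless remainder $S$, then $I-RT$ corrects any vector so that it obeys the constraint. One can therefore build an object without the constraint and correct it afterwards. Our spaces belong to the limiting case $Y=\{0\}$: the ball algebra is $C(\bar\partial,\{0\})$, and $\F(\R^n)$ is the quotient of $L_1(\R^n;\R^n)$ by $L_1(\dv,\{0\})$ \cite{CKK}. We make a similar correction on special classes of data, with remainders that tend to zero. We combine it with a second mechanism. Copies of one configuration, placed at $K$ different scales, share the same lines or circles. Their useful contributions add up to order $K$, while their cost on the shared set has order $\sqrt K$.

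Section~\ref{sec2} constructs an approximate right inverse of the divergence and reduces the Lipschitz case to periodic models (Theorem~\ref{th-real}). Section~\ref{sec3} proves universality for $\F(\R^n)$ and $C^1([0,1]^n)$ (Theorem~\ref{th-free}) and, independently, for $A(\B_n)$ (Theorem~\ref{th-ball}). Section~\ref{sec4} applies these results to cotype and summing operators, to Wasserstein spaces, and to spaces of Lipschitz functions. Section~\ref{sec5} compares them with earlier work. The two appendices prove Lemmas \ref{lem-share} and~\ref{lem-fock}.

\section{Basic results}\label{sec2}

Spaces of holomorphic functions are complex, and the other function spaces are real. We norm $C^1([0,1]^n)$ by $|f(0)|+\sup|\nabla f|$.

For a metric space $(M,d)$ with a base point, $\Lip_0(M)$ is the space of Lipschitz functions vanishing at that point, normed by the Lipschitz constant. The space $\F(M)$ is the closed span of the evaluations $\delta_x$ in $\Lip_0(M)^*$. We use the following standard facts \cite{GK}. One has $\F(M)^*=\Lip_0(M)$. If $M'\subset M$ contains the base point, then $\F(M')\subset\F(M)$ isometrically. A Lipschitz map $\Phi$ from $M$ to a Banach space induces a linear operator on $\F(M)$ of norm $\Lip\Phi$ that takes $\delta_x-\delta_y$ to $\Phi(x)-\Phi(y)$.

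In the definition of a retract a small remainder is allowed. Namely, replacing $J$ by $J(I+S)^{-1}$, we see that
\begin{equation}\label{neumann}
\Psi J=I+S,\ \ \|S\|<1\quad\Longrightarrow\quad
E\text{ is a }\frac{\|J\|\,\|\Psi\|}{1-\|S\|}\text{-retract of }X.
\end{equation}

For a smooth compactly supported vector field $U$ on $\R^3$, put $TU:=-\int\dv U(x)\,\delta_x\,dx\in\F(\R^3)$. Then
\[
\langle TU,f\rangle=\int U\cdot\nabla f\,dx\quad\text{and}\quad\|TU\|\leq\|U\|_{L_1}.
\]
Let $\T:=\R/\mathbb Z$. A \emph{scaling} is a diagonal $3\times3$ matrix with positive diagonal entries.

\begin{lemma}\label{lem-param}
Let $D$ be a scaling, and let $V(x,y)$ be a smooth compactly supported $\R^3$-valued function on $\R^3\times\T^3$. Suppose that $\int V\,dy=0$ and $\dv_y(DV)=0$. Then $V_\lambda(x):=V(x,\lambda Dx)$ satisfies $\|TV_\lambda\|=O(1/\lambda)$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
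We have $\dv V_\lambda=h_\lambda$, where $h:=\dv_xV$ has mean zero in $y$. Put
\[
k:=D^{-1}\nabla_y\Delta_y^{-1}h,\qquad
Rh:=\lambda^{-1}k_\lambda,\qquad Sh:=\lambda^{-1}(\dv_xk)_\lambda.
\]
Then $\dv Rh=h_\lambda+Sh$, so the corrected field $V_\lambda-Rh$ has divergence $-Sh$. Hence
\[
\langle TV_\lambda,f\rangle=\int Rh\cdot\nabla f\,dx+\int (Sh)f\,dx
\quad\text{for }f\in\Lip_0(\R^3).
\]
Both $Rh$ and $Sh$ are uniformly $O(1/\lambda)$ and are supported in a fixed ball, while $|f(x)|\leq|x|\Lip f$.
\end{proof}

A \emph{cell} is a torus $\Omega=(\T^3)^L$, with variables $y_1,\ldots,y_L\in\T^3$, together with scalings $D_1,\ldots,D_L$. We write $\E$ for the mean over $\Omega$. Let $\G(\Omega)$ consist of all fields
\begin{equation}\label{grad}
g=\sum_{l=1}^LD_l\nabla_{y_l}\phi_l(y_1,\ldots,y_l)
\end{equation}
with smooth real $\phi_l$. We write $\G(\Omega;E)$ if the $\phi_l$ take values in $E$. Superscripts $1,2,3$ denote the components of a field.

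Let $E$ be a finite-dimensional normed space whose unit ball is the absolutely convex hull of a finite family $(v_e)_{e\in\mathcal E}$. Define the quotient map $q:\ell_1(\mathcal E)\to E$ by $qz:=\sum z_ev_e$. A \emph{model} of $E$ consists of a cell $\Omega$, a field $\xi\in\G(\Omega;E)$, and smooth fields $Z_e:\Omega\to\R^3$, $e\in\mathcal E$, with the following properties, where $Z_z:=\sum z_eZ_e$:
\begin{itemize}
\item[(a)] $\E Z_e=0$ for each $e$;
\item[(b)] $\E(Z_z\cdot g)=0$ for all $z\in\ker q$ and $g\in\G(\Omega)$;
\item[(c)] $\E(Z_e\cdot\xi)=v_e$ for each $e$.
\end{itemize}
The \emph{cost} of the model in direction $j\in\{1,2,3\}$ is
\[
\cL_j:=\|\xi^j\|_\infty\,\max_e\E|Z_e^j|,
\quad\text{where }\|\xi^j\|_\infty:=\sup_\Omega\|\xi^j\|_E.
\]

\begin{theorem}\label{th-real}
Suppose that $E$ has a model with $\cL_1^{1/2}+\cL_2^{1/2}+\cL_3^{1/2}<c^{1/2}$. Then $E$ is a $c$-retract of $\F(\R^3)$, and $E^*$ is a $c$-retract of $C^1([0,1]^3)$.
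\end{theorem}

\begin{proof}
\emph{Step~$1$.} For any scaling $\Sigma$, the replacement of $D_l,\xi,Z_e$ by $\Sigma D_l,\Sigma\xi,\Sigma^{-1}Z_e$ gives another model. We may therefore assume that
\begin{equation}\label{balanced}
\sum_j\|\xi^j\|_\infty<c^{1/2}\quad\text{and}\quad\max_e\E|Z_e|<c^{1/2}.
\end{equation}

For a function $F$ on $\Omega$, put $F^\lambda(x):=F(\lambda_1D_1x,\ldots,\lambda_LD_Lx)$. We let the parameters tend to infinity one at a time, $\lambda_L$ first and $\lambda_1$ last. We write $o(1)$ for a quantity whose norm has iterated upper limit zero. Finitely many such quantities can be made small simultaneously.

Fix a smooth probability density $\varrho$ supported in $(0,1)^3$, and a function $\chi\in C_0^\infty(\R^3;[0,1])$ equal to $1$ on its support. Averaging over one periodic variable at a time gives
\begin{equation}\label{average}
\int\varrho F^\lambda\,dx=\E F+o(1)\quad\text{for every continuous }F.
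\end{equation}

\emph{Step~$2$.} Let $\phi_l$ be the potentials of $\xi$ in \eqref{grad}. Define
\[
\Phi:=\chi\sum_l\lambda_l^{-1}\phi_l^\lambda
\quad\text{and}\quad Uz:=\varrho Z_z^\lambda.
\]
Then $\nabla\Phi=\chi\xi^\lambda+o(1)$ uniformly on $\R^3$. Let $\Psi:\F(\R^3)\to E$ be the operator induced by $\Phi$. Using \eqref{average}, we get
\begin{equation}\label{three}
\begin{gathered}
\|\Psi\|\leq\sum_j\|\xi^j\|_\infty+o(1),\qquad
\|U\|_{\ell_1\to L_1}\leq\max_e\E|Z_e|+o(1),\\
\Psi TUz=\int Uz\cdot\nabla\Phi\,dx=qz+o(1).
\end{gathered}
\end{equation}

Let $z\in\ker q$, and let $\E_l$ denote the mean over $y_{l+1},\ldots,y_L$. By (a), $Z_z$ is the sum of the fields $d_l:=\E_lZ_z-\E_{l-1}Z_z$. Each $d_l$ has mean zero in $y_l$, and (b) gives $\dv_{y_l}(D_ld_l)=0$. For fixed $\lambda_1,\ldots,\lambda_{l-1}$, Lemma~\ref{lem-param} applies to
\[
V(x,y):=\varrho(x)\,d_l(\lambda_1D_1x,\ldots,\lambda_{l-1}D_{l-1}x,y).
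\]
Summing over $l$, we obtain $TUz=o(1)$.

\emph{Step~$3$.} Fix a linear right inverse $s$ of $q$, and put $J:=TUs$. Since $I-sq$ takes values in $\ker q$, we have $Jq=TU+o(1)$. Thus
\[
\|J\|=\|Jq\|\leq\|U\|+o(1)\quad\text{and}\quad\Psi J=I+o(1).
\]
The first assertion now follows from \eqref{neumann}, \eqref{balanced}, and \eqref{three}.

For the second, map $v^*\in E^*$ to $v^*\circ(\Phi-\Phi(0))\in C^1([0,1]^3)$, and map $f\in C^1([0,1]^3)$ to the functional $v\mapsto\int Usv\cdot\nabla f\,dx$. The first operator has norm at most $\|\Psi\|$. The second has norm at most $\|J\|$, because $f$ extends to $\R^3$ with the same Lipschitz constant. Their composition is $(\Psi J)^*$, so \eqref{neumann} applies again.
\end{proof}

\section{Main results}\label{sec3}

\begin{theorem}\label{th-free}
The spaces $\F(\R^n)$ and $C^1([0,1]^n)$ are universal for every $n\geq3$.
\end{theorem}

We will build a crude model and improve it three times, once in each direction. This requires a second notion of cost.

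A \emph{$j$-weight} on a cell is a strictly positive smooth function that does not depend on the $j$-th coordinate of any of the variables $y_l$. Fix a Euclidean norm $|\cdot|\geq\|\cdot\|$ on $E$. For a family of scalars $W=(W_e)$, write $|W|^2:=\sum_eW_e^2$. The \emph{quadratic cost} of a model in direction $j$ is
\[
\cQ_j:=\inf_B\bigl(\E(B|\xi^j|^2)\cdot\E(|Z^j|^2/B)\bigr)^{1/2},
\]
where $B$ ranges over the $j$-weights.

\begin{lemma}\label{lem-share}
Let a model of $E$ and a direction $i$ be given. Suppose that $Z_e^i=Y_e+W_e$, where $Y_e$ and $W_e$ are smooth and $\E W_e=0$. Suppose also that an $i$-weight $B$ and numbers $u,w>0$ satisfy
\[
\E B=1,\qquad\E(B|\xi^i|^2)\leq u^2,\qquad\E(|W|^2/B)\leq w^2.
\]
Let $K\geq1$ be an integer, and let $0<\eps<1/2$. Then $E$ has a model whose costs, marked by primes, satisfy
\begin{equation}\label{gain}
\cL_i'\leq\frac1{1-\eps}\Bigl(\|\xi^i\|_\infty+2u\sqrt{K/\eps}\Bigr)
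\Bigl(\max_e\E|Y_e|+\frac w{\sqrt K}\Bigr)
\end{equation}
and, for each $j\neq i$, one of the inequalities
\begin{equation}\label{keep}
\cL_j'\leq\frac{1+\eps}{1-\eps}\,\cL_j,\qquad\qquad\cQ_j'\leq5\cQ_j+\eps.
\end{equation}
For each $j\neq i$ we may prescribe which of the two holds.
\end{lemma}

The proof is given in Appendix~A.

\begin{proof}[Proof of Theorem~$\ref{th-free}$]
The spaces for $n=3$ are $1$-retracts of those for larger $n$, so let $n=3$. In the first three steps we treat $E=\F(M)$, where $M=\{1,\ldots,r\}$, $r\geq2$, carries a metric $d$. The unit ball of $E$ is the absolutely convex hull of the vectors
\[
v_e:=(\delta_b-\delta_a)/d(a,b),\qquad e=(a,b),\ a<b.
\]
Multiplying $d$ by a constant does not change $E$ up to isometry, so we may take the diameter of $M$ as small as we wish. Fix $\eps\in(0,1/2)$.

\emph{Step~$1$.} We draw $M$ in $\T^3$. Choose pairwise disjoint intervals $[h_e,h_e']\subset(0,1)$ of lengths $(1+\eps)d(a,b)$. Choose also a smooth curve $\Gamma:\T\to E$ with $\|\Gamma'\|\leq1$ such that $\Gamma=\delta_a$ near $h_e$ and $\Gamma=\delta_b$ near $h_e'$ for every $e=(a,b)$. These choices are possible when the diameter is small.

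Put $p_a:=a/(r+1)$. Take functions $g_a\in C^\infty(\T;[0,1])$ with disjoint supports and with $g_a=1$ near $p_a$. Define
\[
\phi(x):=\Gamma(x_3)+\sum_ag_a(x_1)g_a(x_2)\bigl(\delta_a-\Gamma(x_3)\bigr),\qquad x\in\T^3.
\]
Then $\|\partial_3\phi\|\leq1$. Moreover, $\phi$ is constant near each of the circles
\begin{equation}\label{circles}
\T\times\{p_a\}\times\{h_e\},\qquad
\{p_b\}\times\T\times\{h_e'\},\qquad
\{p_k\}\times\{p_k\}\times\T,
\end{equation}
where $e=(a,b)$ and $k\in M$. Its values there are $\delta_a$, $\delta_b$, and $\delta_k$, respectively.

For $e=(a,b)$, consider the polygonal path in $\R^3$ with successive vertices
\begin{gather*}
(p_a,p_a,0),\quad(p_a,p_a,h_e),\quad(p_b,p_a,h_e),\\
(p_b,p_a,h_e'),\quad(p_b,p_b,h_e'),\quad(p_b,p_b,0).
\end{gather*}
Its third segment is vertical and has length $(1+\eps)d(a,b)$. The other four segments run along circles \eqref{circles}. Convolve the oriented tangent measure of this path with a smooth even probability density $\mu$ of small support, the same for all $e$. Divide by $d(a,b)$ and periodize. The resulting field $P_e$ on $\T^3$ satisfies
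\begin{gather*}
\int P_e\cdot\nabla f\,dx=\frac{(\mu*f)(p_b,p_b,0)-(\mu*f)(p_a,p_a,0)}{d(a,b)},\\
\int P_e\,dx=\frac{p_b-p_a}{d(a,b)}\,(1,1,0)
\end{gather*}
for all smooth $f$ on $\T^3$. Hence $\int P_e\cdot\nabla\phi\,dx=v_e$. If $z\in\ker q$, the same formulas show that $\sum z_eP_e$ has zero divergence and zero mean.

\emph{Step~$2$.} Take $\sigma\in C^\infty(\T^3;[-1,1])$ with $\E\sigma=0$ and $\E\sigma^2\geq(1+\eps)^{-1}$. On the cell $(\T^3)^2$ with $D_1=D_2=I$, put
\[
\xi:=\sigma(y_1)\nabla\phi(y_2),\qquad Z_e:=\sigma(y_1)P_e(y_2)/\E\sigma^2.
\]
By Step~1 this is a model, and $\|\xi^3\|_\infty\leq1$. Write $Z_e^3=Y_e+W_e$, where $Y_e$ comes from the third segment of the path and $W_e$ from the first and fifth. Then $\E|Y_e|\leq(1+\eps)^2$ and $\E W_e=0$.

If the support of $\mu$ is small enough, there are smooth functions $B_j(y_2)\geq0$, $j=1,2,3$, with the following properties. Each $B_j$ is independent of the $j$-th coordinate and satisfies $B_j\xi^j=0$. Further, $B_1$, $B_2$, and $B_3$ equal $1$ on the supports of $Z^1$, $Z^2$, and $W$, respectively. Indeed, take cutoff functions of thin tubes around the circles \eqref{circles} of direction $j$. The weights $B_j+\nu$ with $\nu\to0+$ show that $\cQ_1=\cQ_2=0$.

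\emph{Step~$3$.} Apply Lemma~\ref{lem-share} with $i=3$ and $B:=(B_3+\nu)/\E(B_3+\nu)$. As $\nu\to0+$, we can keep $w$ fixed and let $u\to0$. Choosing first $K$ large and then $\nu$ small, we get a model with
\[
\cL_3\leq1+O(\eps),\qquad\cQ_2\leq\eps,\qquad\cQ_1\leq\eps.
\]
The implied constants in this step are absolute.

Apply the lemma to this model with $i=2$, $Y=0$, and $W=Z^2$. We can choose $B,u,w$ so that $uw\leq2\eps$. For large $K$ the right side of \eqref{gain} is at most $9\sqrt\eps$. We prescribe the first inequality of \eqref{keep} for $j=3$ and the second for $j=1$. This gives a model with
\[
\cL_3\leq1+O(\eps),\qquad\cL_2=O(\sqrt\eps),\qquad\cQ_1\leq6\eps.
\]

Finally, apply the lemma with $i=1$, $Y=0$, $W=Z^1$, $uw\leq7\eps$, and large $K$. We prescribe the first inequality of \eqref{keep} for both other directions. We obtain
\[
\cL_3\leq1+O(\eps),\qquad\cL_2=O(\sqrt\eps),\qquad\cL_1=O(\sqrt\eps).
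\]
Since $\eps$ is arbitrary, Theorem~\ref{th-real} shows that $\F(M)$ is a $c$-retract of $\F(\R^3)$ and that $\F(M)^*$ is a $c$-retract of $C^1([0,1]^3)$ for every $c>1$.

\emph{Step~$4$.} Let $E$ be any finite-dimensional normed space. The identity map of $E$ induces a contraction $\beta:\F(E)\to E$. By the theorem of Godefroy and Kalton \cite[Theorem~3.1]{GK}, valid for all separable Banach spaces, $\beta$ has a linear isometric right inverse. Approximate it by an operator with values in $\F(M)$ for a finite set $M\subset E$ containing $0$. By \eqref{neumann}, for each $c>1$ the space $E$ is a $c$-retract of some such $\F(M)$, and then $E^*$ is a $c$-retract of $\F(M)^*$. Step~3 completes the proof.
\end{proof}

We turn to holomorphic functions.

\begin{theorem}\label{th-ball}
The space $A(\B_n)$ is universal for every $n\geq3$.
\end{theorem}

Let $f_N$ denote the homogeneous part of degree $N$ of a holomorphic function $f$. Let $\mathcal H$ be the space of entire functions on $\C^2$ with finite norm
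\[
\|F\|_*:=\sup_{w\in\C^2}|F(w)|\exp(-|w|^2/2).
\]
The map $f\mapsto f_N$ is an average of rotations with unimodular coefficients, so it is a contraction on both $\mathcal H$ and $A(\B_3)$. The next lemma takes the place of the drawing of $M$. It is proved in Appendix~B.

\begin{lemma}\label{lem-fock}
Let $E\subset\mathcal H$ be a linear space of homogeneous polynomials of degree $d\geq1$. Let $\pi$ be a linear projection of the space of all such polynomials onto $E$, and put $\Pi F:=\pi F_d$. For every $\eps>0$ there are distinct points $w_1,\ldots,w_r\in\C^2$, a number $\Lambda_0$, and a linear operator $\Phi:E\to\mathcal H$ such that:
\begin{itemize}
\item[(i)] each $\Phi v$ is a polynomial vanishing at $w_1,\ldots,w_r$;
\item[(ii)] $\|\Phi\|\leq1+\eps$ and $\|\Pi\Phi-I\|\leq\eps$;
\item[(iii)] $\|\Pi F\|_*\leq(1+\eps)\|F\|_*+\Lambda_0\sum_j|F(w_j)|$ for all $F\in\mathcal H$.
\end{itemize}
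\end{lemma}

\begin{proof}[Proof of Theorem~$\ref{th-ball}$]
\emph{Step~$1$.} Again it suffices to take $n=3$. Every finite-dimensional complex normed space embeds almost isometrically into some $\ell_\infty^k$. Let $\zeta_1,\ldots,\zeta_k\in\C^2$ be pairwise non-proportional unit vectors. The map $z\mapsto\sum z_j\langle w,\zeta_j\rangle^d$ embeds $\ell_\infty^k$ into $A(\B_2)$ with distortion tending to $1$ as $d\to\infty$. On homogeneous polynomials of degree $d$, the norms of $A(\B_2)$ and $\mathcal H$ are proportional. We may therefore assume that $E$ is as in Lemma~\ref{lem-fock}. Apply this lemma with $0<\eps<1/4$.

\emph{Step~$2$.} For a unit vector $p\in\C^3$, fix a linear isometry $\iota_p:\C^2\to p^\perp$, and let $O_p:=\{\zeta p:|\zeta|=1\}$. The formula
\begin{equation}\label{chart}
F(w)=f(p+N^{-1/2}\iota_pw)
\end{equation}
is a bijection between homogeneous polynomials $f$ of degree $N$ on $\C^3$ and polynomials $F$ of degree at most $N$ on $\C^2$. By homogeneity,
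\begin{equation}\label{norms}
\|f\|_{A(\B_3)}=\sup_w|F(w)|(1+|w|^2/N)^{-N/2}\geq\|F\|_*.
\end{equation}
Normalize the vectors $p+N^{-1/2}\iota_pw_j$, $1\leq j\leq r$, and call the results the \emph{children} of $p$. They are pairwise non-proportional and tend to $p$ as $N\to\infty$.

For large $N$, let $\Phi_{p,N}v$ be the polynomial $f$ that corresponds to $F=\Phi v$. It vanishes on $O_{p'}$ for every child $p'$. The weights in \eqref{norms} decrease to $\exp(-|w|^2/2)$, so $\|\Phi_{p,N}\|\to\|\Phi\|$. If $d'$ bounds the degrees of the polynomials $\Phi v$, then
\[
|(\Phi_{p,N}v)(z)|\leq CN^{d'/2}|\langle z,p\rangle|^{N-d'}\|v\|\quad\text{for }|z|\leq1.
\]
Hence $\Phi_{p,N}v\to0$ on the closed ball outside any neighbourhood of $O_p$, uniformly in $z$ and in $\|v\|\leq1$.

For $f\in A(\B_3)$, put $\Pi_{p,N}f:=\Pi F$, where $F$ corresponds to $f_N$ by \eqref{chart}. Then $\Pi_{p,N}\Phi_{p,N}=\Pi\Phi$. If $\tilde p$ is not proportional to $p$, then $\Pi_{p,N}\Phi_{\tilde p,N}\to0$, because $\|\Pi F\|_*\leq C\sup_{|w|\leq1}|F(w)|$. Finally, (iii) and \eqref{norms} give
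\begin{equation}\label{local}
\|\Pi_{p,N}f\|\leq(1+\eps)\|f\|+\frac\Lambda r\sum_{p'\text{ child of }p}|f_N(p')|,
\end{equation}
where $\Lambda:=r\Lambda_0\max_j\exp(|w_j|^2/2)$ is independent of $p$ and $N$.

\emph{Step~$3$.} Fix an integer $K\geq1$. Put $N_0:=0$, and let $\mathcal N_0$ consist of one unit vector. For $m=1,\ldots,K$ we choose an integer $N_m>N_{m-1}$. We let $\mathcal N_m$ be the set of children of the points of $\mathcal N_{m-1}$ for $N=N_m$, and we put
\[
\Phi_m:=\sum_{p\in\mathcal N_{m-1}}\Phi_{p,N_m},\qquad
\Pi_m:=r^{1-m}\sum_{p\in\mathcal N_{m-1}}\Pi_{p,N_m},\qquad
J_m:=\sum_{l\leq m}\Phi_l.
\]
If each $N_m$ is large enough, the following properties hold:
\begin{itemize}
\item[(1)] $\mathcal N_m$ consists of $r^m$ pairwise non-proportional vectors;
\item[(2)] $\|J_m\|<1+3\eps$;
\item[(3)] $|J_mv|<\eps$ on $O_p$ whenever $p\in\mathcal N_m$ and $\|v\|\leq1$;
\item[(4)] $\|\Pi_m\Phi_m-I\|\leq2\eps$;
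\item[(5)] $|g(p')-g(p)|\leq K^{-2}\|g\|$ whenever $p'\in\mathcal N_m$ is a child of $p$ and $g$ is a polynomial of degree at most $N_{m-1}$.
\end{itemize}

We check this by induction, with $J_0=0$. Properties (1) and (5) hold because children tend to their parents, and (4) follows from Step~2. By the induction hypothesis and compactness, there is a neighbourhood $G$ of the circles $O_p$, $p\in\mathcal N_{m-1}$, on which $|J_{m-1}v|\leq\eps'\|v\|$ with some $\eps'<\eps$. These circles are disjoint, so $\|\Phi_m\|<1+2\eps$ for large $N_m$. Moreover, $\Phi_m\to0$ uniformly outside $G$. This gives (2). The circle of a child lies in $G$ for large $N_m$. On it, the summand of $\Phi_m$ that belongs to the parent vanishes, and the other summands tend to zero. This gives~(3).

\emph{Step~$4$.} Put $J:=J_K$ and $\Psi:=K^{-1}\sum_m\Pi_m$. The degrees $N_m$ are distinct, so $\Pi_m\Phi_l=0$ for $l\neq m$. Hence $\|\Psi J-I\|\leq2\eps$.

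Let $\|f\|\leq1$. Each $p\in\mathcal N_m$ has $r^{K-m}$ descendants $p'\in\mathcal N_K$, and $|f_{N_m}(p)-f_{N_m}(p')|\leq1/K$ by (5). Thus \eqref{local} yields
\[
\|\Psi f\|\leq1+\eps+\frac\Lambda K+\frac\Lambda K\,r^{-K}\sum_{p'\in\mathcal N_K}\sum_{m=1}^K|f_{N_m}(p')|.
\]
The numbers $f_{N_m}(p')$ are distinct Fourier coefficients of $\zeta\mapsto f(\zeta p')$. By the Cauchy--Schwarz and Bessel inequalities, the inner sum is at most $\sqrt K$. Hence $\|\Psi\|\leq1+2\eps$ for large $K$. Since $\eps$ is arbitrary, (2) and \eqref{neumann} complete the proof.
\end{proof}

\section{Applications to cotype, Wasserstein spaces, and Lipschitz spaces}\label{sec4}

\begin{theorem}\label{th-cotype}
Let $n\geq3$, and let $X$ be one of the spaces $\F(\R^n)$, $C^1([0,1]^n)$, $A(\B_n)$, or the dual of one of them. Then $X$ has no finite cotype. Moreover, for $p=1$ and $p=2$ there is a bounded operator $X\to\ell_p$ that is not $2$-summing, and hence not absolutely summing.
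\end{theorem}

\begin{proof}
Universality passes to the dual space by taking adjoints, so $X$ is universal. In particular, it contains the spaces $\ell_\infty^k$ uniformly, which rules out finite cotype. Suppose that all bounded operators $X\to\ell_p$ were $2$-summing. By the closed graph theorem, their $2$-summing norms would be at most $C$ times their operator norms. The identity of $\ell_p^k$ would then have $2$-summing norm at most $2C$ for every $k$. But this norm equals $\sqrt k$ for every $k$-dimensional space.
\end{proof}

Let $\mathcal P_1(\R^3)$ be the space of probability measures with finite first moment, endowed with the Wasserstein distance $\mathsf W_1$.

\begin{theorem}\label{th-wass}
For every finite metric space $(M,d)$ and every $c>1$ there are finitely supported measures $\nu_a\in\mathcal P_1(\R^3)$, $a\in M$, such that
\[
d(a,b)\leq\mathsf W_1(\nu_a,\nu_b)\leq c\,d(a,b)\quad\text{for all }a,b\in M.
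\]
\end{theorem}

\begin{proof}
The space $M$ embeds isometrically into $\F(M)$. By Theorem~\ref{th-free}, there is an embedding $a\mapsto\mu_a$ of $M$ into $\F(\R^3)$ with distortion less than $c$. By density, we may take the $\mu_a$ to be finitely supported signed measures of total mass zero. Put $\mu:=\sum_a|\mu_a|$ and $\nu_a:=(\mu+\mu_a)/\mu(\R^3)$. The Kantorovich--Rubinstein duality gives $\mathsf W_1(\nu_a,\nu_b)=\|\mu_a-\mu_b\|_{\F(\R^3)}/\mu(\R^3)$. A dilation of $\R^3$ provides the required normalization.
\end{proof}

\begin{theorem}\label{th-lip}
Let $X$ be a separable real Banach space of dimension at least $3$. Then $\Lip_0(X)$ is isomorphic to $\Lip_0(\R^3)$. This space contains a complemented copy of the dual of every separable Banach space. In particular, it fails the approximation, Dunford--Pettis, and Grothendieck properties.
\end{theorem}

\begin{proof}
Let $(G_k)$ be a sequence of finite-dimensional spaces that is dense in the Banach--Mazur sense and in which each term occurs infinitely often. Let $C_1$ be its $\ell_1$-sum. We use two known theorems. By Johnson \cite{Johnson}, the dual of every separable Banach space is isomorphic to a complemented subspace of $C_1^*$. By Kaufmann \cite{Kaufmann}, $\F(\R^3)$ is isomorphic to the $\ell_1$-sum of countably many copies of itself.

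Kaufmann's theorem and Theorem~\ref{th-free} show that $\F(\R^3)$ contains a complemented copy of $C_1$. So does $\F(X)$, since $X$ has a complemented three-dimensional subspace. Thus $C_1^*$ is isomorphic to a complemented subspace of $\Lip_0(X)$. The converse holds by Johnson's theorem. Since $C_1^*$ is isomorphic to its countable $\ell_\infty$-sum, Pe{\l}czy\'nski's decomposition method gives $\Lip_0(X)\simeq C_1^*$. This proves the first two assertions.

The three listed properties pass to complemented subspaces. They fail, respectively, for the dual of Enflo's separable space without the approximation property \cite{Enflo}, for $\ell_2$, and for $\ell_1$.
\end{proof}

\section{Historical comments}\label{sec5}

The closest predecessor of Theorems \ref{th-free} and \ref{th-wass} is due to Andoni, Naor, and Neiman \cite{ANN}. For $p>1$ they embed the snowflake $(M,d^{1/p})$ of any finite metric space almost isometrically into $\mathcal P_p(\R^3)$, and they leave $p=1$ open. Theorem~\ref{th-wass} is this endpoint. The idea of drawing a graph in $\R^3$ along which transport is cheap is theirs. Their saving comes from the exponent $p>1$, whereas ours comes from cancellation between scales.

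Kislyakov \cite{Kislyakov} and Naor and Schechtman \cite{NS} showed that $C^1([0,1]^2)^*$ and $\F(\R^2)$ do not embed into an $L_1$-space. This does not exclude cotype~$2$. Other known results pointed to a similarity with $C(K)$ and $L_1$. Bourgain \cite{BDP} proved the Dunford--Pettis property for ball algebras and spaces of smooth functions. C\'uth, Doucha, and Wojtaszczyk \cite{CDW} proved that $\F(\R^n)$ is weakly sequentially complete. Theorem~\ref{th-cotype} shows that the similarity does not extend to the local structure when $n\geq3$. The isomorphic classification of the spaces $\Lip_0(\R^n)$ is discussed by Candido, C\'uth, and Doucha \cite{CCD}. Theorem~\ref{th-lip} leaves only the position of $\Lip_0(\R^2)$ undetermined. To our knowledge, Theorems \ref{th-free} and \ref{th-ball} were not known for any finite~$n$.

The corrections in Lemmas \ref{lem-param} and \ref{lem-fock} resemble the scheme $P=I-RT$ of \cite[Section~2]{CM} and \cite[Chapter~1, Section~14.3]{LM}. Several tools are borrowed. Fields of the form \eqref{grad} and their periodic correctors come from reiterated homogenization \cite{AB}. Flows concentrated in disjoint straight tubes are the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. The repetition of a configuration at smaller scales along its own lines was suggested by the constructions of Burago and Kleiner \cite{BK} and McMullen \cite{McMullen}.

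Both proofs need three variables. In the plane, the paths used for Theorem~\ref{th-free} would have to cross. For $\B_2$, Lemma~\ref{lem-fock} would involve homogeneous polynomials in one variable, which form a one-dimensional space. We prove nothing about $\F(\R^2)$, $A(\B_2)$, or the polydisc algebras.

\section{Appendix A}\label{sec6}

\begin{proof}[Proof of Lemma~$\ref{lem-share}$]
For $j\neq i$, let $j^*$ denote the direction different from both $i$ and $j$. Let $\mathbf e_i$ be the $i$-th coordinate vector.

\emph{Step~$1$.} We make room for further copies of the model. Append a last variable $t=(t_1,t_2,t_3)\in\T^3$, with scaling $I$, to obtain a cell $\tilde\Omega=\Omega\times\T^3$. Let $t'\in[0,1)^2$ be the pair of coordinates of $t$ other than $t_i$.

Choose a smooth function $\alpha:\T\to[0,1+\eps]$ of mean $1$ that vanishes on $[0,\eps/4]$. Choose $\psi,\psi_1\in C_0^\infty((0,1)^2)$ such that $0\leq\psi\leq1+1/K$, $\int\psi=1$, $0\leq\psi_1\leq1$, and $\psi_1=1$ on the support of $\psi$. Take $H$ so large that $\rho:=(B/H)^{1/2}\leq\eps/4$, and put
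\[
b:=H\psi(t'/\rho),\qquad\eta:=\psi_1(t'/\rho).
\]
These functions are smooth on $\tilde\Omega$ and satisfy
\begin{equation}\label{host}
\begin{gathered}
\int b\,dt=B,\qquad\eta b=b,\qquad\eta\,\alpha(t_j)=0\ \text{ for }j\neq i,\\
\E\eta\leq1/H,\qquad\E b^2\leq(1+1/K)H.
\end{gathered}
\end{equation}
The function $b$ does not depend on the $i$-th coordinate of any variable. Hence
\begin{equation}\label{orth}
\E g=0\quad\text{and}\quad\E(bg^i)=0\quad\text{for all }g\in\G(\tilde\Omega).
\end{equation}

Put $\theta_e:=W_e/B$ and, for $j\neq i$,
\[
\tilde\xi^i:=\xi^i,\qquad\tilde\xi^j:=\alpha(t_j)\xi^j,\qquad
\tilde Z_e^i:=Y_e+\theta_eb,\qquad\tilde Z_e^j:=\alpha(t_{j^*})Z_e^j.
\]
The difference $\tilde\xi-\xi$ is a gradient in $t$, because $\alpha-1$ has a periodic primitive. Also $\dv_t\tilde Z_e=0$ and $\int\tilde Z_e\,dt=Z_e$. Thus $(\tilde\Omega,\tilde\xi,\tilde Z)$ is a model. Setting $V_e:=\tilde Z_e-\theta_eb\,\mathbf e_i$, we have
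\begin{equation}\label{means}
\E V_e=0,\qquad\E(b\theta_e)=0,\qquad\E(b\theta_e^2)\leq w^2,\qquad\E(b|\xi^i|^2)\leq u^2.
\end{equation}

\emph{Step~$2$.} Let $s_i:=1$, and let $s_j\geq1$, $j\neq i$, be parameters. Put $\Sigma:=\operatorname{diag}(s_1,s_2,s_3)$. Form the cell $\Omega':=\tilde\Omega^K$, with blocks of variables $\omega_1,\ldots,\omega_K$ in this order. The scalings of the $m$-th block are those of $\tilde\Omega$ multiplied by $\Sigma^m$.

Put $R:=2u\sqrt{K/\eps}$. Take a smooth function $\zeta:E\to[0,1]$ with $\zeta(v)=1$ for $|v|\leq R/2$ and $\zeta(v)=0$ for $|v|\geq R$. Define
\[
\sigma_m:=\sum_{l\leq m}\xi^i(\omega_l),\qquad
\beta_m:=\prod_{l\leq m}b(\omega_l),\qquad
\tau_m:=\prod_{l\leq m}\eta(\omega_l)\zeta(\sigma_l),
\]
with $\sigma_0=0$ and $\beta_0=\tau_0=1$.

Let $\mathbb P$ be the probability measure on $\Omega'$ with density $\beta_K$. Under $\mathbb P$ the blocks are independent, and $\eta(\omega_l)=1$ almost surely. By \eqref{orth} and \eqref{means}, the vectors $\xi^i(\omega_l)$ have mean zero and second moment at most $u^2$. Kolmogorov's maximal inequality gives $\mathbb P(\max_m|\sigma_m|>R/2)\leq4Ku^2/R^2=\eps$. Therefore
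\[
\kappa:=\frac1K\sum_{m=1}^K\E(\beta_{m-1}\tau_{m-1})\geq1-\eps.
\]
The new fields are
\begin{align*}
\xi'&:=\sum_{m=1}^K\tau_{m-1}\Sigma^m\tilde\xi(\omega_m),\\
Z_e'&:=\frac1{\kappa K}\sum_{l=1}^K\Bigl(\beta_{l-1}\Sigma^{-l}V_e(\omega_l)+\beta_K\theta_e(\omega_l)\,\mathbf e_i\Bigr).
\end{align*}
All the terms with $\theta_e$ carry the same density $\beta_K$, which is what lets them cancel.

\emph{Step~$3$.} We verify that this is a model. Since $\tau_{m-1}$ depends only on earlier blocks, $\xi'\in\G(\Omega';E)$. Property (a) follows from \eqref{means}.

Every element of $\G(\Omega')$ is a sum of fields $\Sigma^mg(\omega_1,\ldots,\omega_m)$, where $g$ belongs to $\G(\tilde\Omega)$ as a function of $\omega_m$. For such a field,
\begin{equation}\label{pairing}
\E(Z_e'\cdot\Sigma^mg)=\frac1{\kappa K}\,\E\bigl(\beta_{m-1}\tilde Z_e(\omega_m)\cdot g\bigr).
\end{equation}
Indeed, the terms of $Z_e'$ with $l>m$ vanish on integration in $\omega_l$, by \eqref{means}. Those with $l<m$ vanish on integration in $\omega_m$, by \eqref{orth}. The term with $l=m$ gives the right side, since $s_i=1$ and $\E b=1$.

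Property (b) follows from \eqref{pairing} and Step~1. Applying \eqref{pairing} to $g=\tau_{m-1}\tilde\xi(\omega_m)$ and summing over $m$, we obtain (c) by the definition of $\kappa$.

\emph{Step~$4$.} We estimate the cost in direction $i$. Summation by parts gives
\[
\xi'^{\,i}=\sum_{m=1}^{K-1}(\tau_{m-1}-\tau_m)\sigma_m+\tau_{K-1}\sigma_K,
\]
which is a convex combination. If the coefficient of $\sigma_m$ is nonzero, then $\tau_{m-1}\neq0$, and so $|\sigma_{m-1}|\leq R$. Hence $\|\xi'^{\,i}\|_\infty\leq R+\|\xi^i\|_\infty$.

Under $\mathbb P$, the variables $\theta_e(\omega_l)$ are independent and centred, with variance at most $w^2$. Thus
\[
\E|Z_e'^{\,i}|\leq\frac1{\kappa K}\bigl(K\,\E|Y_e|+w\sqrt K\bigr).
\]
This proves \eqref{gain}, whatever the parameters $s_j$ are.

\emph{Step~$5$.} Fix $j\neq i$, and write $s:=s_j$. We have
\[
\xi'^{\,j}=\sum_m\tau_{m-1}s^m\tilde\xi^j(\omega_m),\qquad
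Z_e'^{\,j}=\frac1{\kappa K}\sum_m\beta_{m-1}s^{-m}\tilde Z_e^j(\omega_m).
\]
These functions do not involve $s_{j^*}$, so the two parameters can be chosen independently.

For the first inequality of \eqref{keep}, take $s=1$. If $\tilde\xi^j(\omega_m)\neq0$, then $\eta(\omega_m)=0$ by \eqref{host}, and all later terms of $\xi'^{\,j}$ vanish. So at most one term is nonzero at each point, and $\|\xi'^{\,j}\|_\infty\leq(1+\eps)\|\xi^j\|_\infty$. Also $\E|Z_e'^{\,j}|\leq\kappa^{-1}\E|Z_e^j|$. The inequality follows.

For the second, take any $j$-weight $C$ on $\Omega$, and put
\[
\tilde C:=\alpha(t_{j^*})C,\qquad\vartheta:=Z^j/C,\qquad
C':=\sum_{m=1}^KH^{m-1}s^{-2m}\tilde C(\omega_m).
\]
Then $\tilde Z^j=\tilde C\vartheta$, and $C'+\nu$ is a $j$-weight on $\Omega'$ for each $\nu>0$. The Cauchy--Schwarz inequality gives
\[
|Z'^{\,j}|^2\leq\frac{C'}{\kappa^2K^2}\sum_mH^{1-m}\beta_{m-1}^2\,(\tilde C|\vartheta|^2)(\omega_m).
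\]
By \eqref{host}, $H^{1-m}\E\beta_{m-1}^2\leq(1+1/K)^K<3$. Since $\kappa>1/2$, we get
\begin{equation}\label{flux}
\E\frac{|Z'^{\,j}|^2}{C'+\nu}\leq\frac{12}K\,\E\frac{|Z^j|^2}C.
\end{equation}

If $\tilde C(\omega_m)\neq0$, then again $\eta(\omega_m)=0$, and only the first $m$ terms of $\xi'^{\,j}$ remain. Hence, as $s\to\infty$,
\begin{align*}
\E(C'|\xi'^{\,j}|^2)
&=\sum_mH^{m-1}\,\E\Bigl(\tilde C(\omega_m)\Bigl|\sum_{l\leq m}\tau_{l-1}s^{l-m}\tilde\xi^j(\omega_l)\Bigr|^2\Bigr)\\
&\longrightarrow\sum_mH^{m-1}\,\E\tau_{m-1}^2\cdot\E(\tilde C|\tilde\xi^j|^2)
\leq\tfrac32K\,\E(C|\xi^j|^2).
\end{align*}
Here we used $\E\tau_{m-1}^2\leq(\E\eta)^{m-1}\leq H^{1-m}$ and $\int\alpha^2\leq1+\eps$. Multiply this bound by \eqref{flux}, and note that $\sqrt{18}<5$. Choosing first $C$ nearly optimal for $\cQ_j$, then $s$ large, and then $\nu$ small, we obtain $\cQ_j'\leq5\cQ_j+\eps$.
\end{proof}

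\section{Appendix B}\label{sec7}

We use the theorem of Motzkin and Taussky \cite{MT}: every pair of commuting complex matrices is a limit of pairs of simultaneously diagonalizable matrices.

\begin{proof}[Proof of Lemma~$\ref{lem-fock}$]
\emph{Step~$1$.} The span $\mathcal I$ of $E$ and of all monomials of degree greater than $d$ is an ideal in the polynomial ring on $\C^2$. Let $\mathcal A$ be the finite-dimensional quotient algebra, with any norm and with unit $\mathbf1$. Let $X=(X_1,X_2)$ be the operators of multiplication by the two coordinates on $\mathcal A$. Define $T:\mathcal H\to\mathcal A$ by $TF:=F(X)\mathbf1$, using the Taylor series of $F$. Then $TF$ is the class of $F_0+\cdots+F_d$.

If $TF=0$, then $F_d\in E$. Hence the linear map $F\mapsto F_d-\pi F_d$ factors through $T$, and
\begin{equation}\label{factor}
\|\Pi F\|_*\leq\|F_d\|_*+\|F_d-\pi F_d\|_*\leq\|F\|_*+C\|TF\|.
\end{equation}

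\emph{Step~$2$.} Choose simultaneously diagonalizable pairs $X^\nu\to X$, and put $T_\nu F:=F(X^\nu)\mathbf1$. By Cauchy's inequalities, the Taylor coefficients of functions in the unit ball of $\mathcal H$ decay uniformly and faster than any geometric progression. Hence $\|T_\nu-T\|\to0$.

Fix a linear right inverse $R$ of $T$ whose values are polynomials. Then $T_\nu R=I+S_\nu$ with $S_\nu\to0$. For large $\nu$, put
\[
\Phi_\nu v:=v-R(I+S_\nu)^{-1}T_\nu v,\qquad v\in E.
\]
This is a polynomial, and $T_\nu\Phi_\nu v=0$. Since $T$ vanishes on $E$, the operators $\Phi_\nu$ converge to the inclusion of $E$ in $\mathcal H$. Fix $\nu$ so large that $\Phi:=\Phi_\nu$ satisfies (ii) and that $C\|T_\nu-T\|\leq\eps$.

\emph{Step~$3$.} Let $w_1,\ldots,w_r$ be the distinct joint eigenvalues of $X^\nu$. In a fixed basis, $F(X^\nu)$ is diagonal with entries $F(w_j)$. Thus $\|T_\nu F\|\leq C'\sum_j|F(w_j)|$, which together with \eqref{factor} gives (iii).

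Since $T_\nu R$ is invertible, every vector of $\mathcal A$ has the form $G(X^\nu)\mathbf1$ for a polynomial $G$. If $T_\nu F=0$, then $F(X^\nu)G(X^\nu)\mathbf1=G(X^\nu)T_\nu F=0$ for all $G$. Hence $F(X^\nu)=0$, that is, $F(w_j)=0$ for each $j$. Taking $F=\Phi v$, we obtain~(i).
\end{proof}

\end{document}
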